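\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\title{Differential invariance of the spectrum of a hypersurface singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
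\DeclareMathOperator{\Gr}{Gr}

\begin{document}
\setlength{\parindent}{0pt}
\parskip .2cm

\begin{abstract}
We prove that the Hodge spectrum of an isolated complex hypersurface singularity of any dimension is preserved by ambient $C^1$ diffeomorphisms. In particular, the geometric genus and the minimal exponent are differential invariants. We also show that, in $n$ variables, the spectrum is preserved by every bi-Lipschitz right equivalence whose derivative stays within $1/(4n^2)$ of the unitary group.
\end{abstract}

\maketitle

\section{Introduction}

One of the basic invariants of an isolated singularity $f:(\C^n,0)\to(\C,0)$ is its spectrum, which arose from Steenbrink's mixed Hodge structure on the vanishing cohomology \cite{St77}. It is a list of rational numbers $0<\alpha_1\le\dots\le\alpha_\mu<n$, where $\mu$ is the Milnor number. It determines the eigenvalues of the monodromy, the geometric genus and the minimal exponent. Varchenko \cite{Va} proved that it is constant in $\mu$-constant families (see also \cite{St85}). For two germs which are not given as members of a family, one would like to know how regular a homeomorphism between them must be in order to preserve the spectrum.

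Continuity is not enough. N\'emethi \cite{Ne} showed that the real Seifert form determines the spectrum modulo $2$, and for plane curves the spectrum is a topological invariant \cite{SSS}. However, the recent counterexample \cite{OA} to Zariski's multiplicity conjecture consists of two topologically equivalent germs with different spectra (see Section \ref{sec:final}). At the other extreme, Ephraim \cite{Ep2} showed that irreducible isolated singularities which are $C^\infty$ equivalent are holomorphically or antiholomorphically equivalent.

For the multiplicity, one derivative suffices, by the classical theorems of Ephraim \cite{Ep1} and of Gau and Lipman \cite{GL}. For the spectrum, the results we know in low regularity concern a single number or a special class of germs. The log canonical threshold $\min(\alpha_1,1)$ is preserved by bi-Lipschitz right equivalence, by Bivi\`a-Ausina and Fukui \cite{BF}, and by embedded contactomorphisms of links, by McLean \cite{Mc}. Fernandes, Medeiros and Sampaio \cite{FMS} proved that the exponents of a Brieskorn--Pham hypersurface are bi-Lipschitz invariants within that class. In a related non-archimedean setting, Bradley-Williams and Halupczok \cite{BH} showed that definable risometries preserve motivic volumes.

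In this article we prove that \emph{the whole spectrum is a $C^1$ invariant in every dimension}: if a $C^1$ diffeomorphism germ of $(\C^n,0)$ carries one isolated hypersurface singularity onto another, then the two have the same spectrum (Theorem \ref{thm:main}). The diffeomorphism is only required to match the zero sets, and nothing is assumed about its derivative. We also prove that the spectrum is preserved by bi-Lipschitz right equivalences whose derivative is within $1/(4n^2)$ of the unitary group (Theorem \ref{thm:lip}). This bound does not depend on the singularities.

Such maps do not act on holomorphic forms or on resolutions, so we work with a metric description of the spectrum. It uses the Witten Laplacian \cite{Wi} of $\re(\tau f)$ for large $\tau$, whose Hodge theory was developed by Cecotti and Vafa \cite{CV}, Fan \cite{Fa}, and Li and Wen \cite{LW}. The proof has four steps.

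\textbf{Step 1.} We replace $f$ by a polynomial and single out the harmonic forms which concentrate at the origin as $\tau\to\infty$. This is the content of Section \ref{sec:witten}.

\textbf{Step 2.} We show in Section \ref{sec:spectrum} that the spectral numbers are the limits of the mean antiholomorphic degrees of these forms. Up to normalization, the operator involved is the supersymmetric index of \cite{CFIV}. In the language of twistor structures, the convergence of its eigenvalues to the spectrum is due to Hertling \cite[Theorem 7.20]{He03} and Sabbah \cite{Sa}. We need the statement for actual differential forms on $\C^n$, together with a decay estimate, and we give a direct proof.

\textbf{Step 3.} In Section \ref{sec:lip} we pull the harmonic forms back by a bi-Lipschitz map with almost unitary derivative. Each spectral number moves by less than $1$. The monodromy forces it to move by an integer, so it does not move at all.

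\textbf{Step 4.} In Section \ref{sec:c1} we show that, up to complex conjugation, a $C^1$ diffeomorphism between the zero sets matches the equations to leading order, and that the antilinear part of its derivative is nilpotent. Step 3 then applies in suitable linear coordinates. The main theorem and its consequences follow in Section \ref{sec:main}.

Section \ref{sec:final} discusses what remains open, including invariance under arbitrary bi-Lipschitz equivalence.

All function germs $f,g$ below are holomorphic in $n\ge2$ variables, vanish at $0$ and have an isolated critical point there. We write $V(f)=f^{-1}(0)$ and $\bar f(x)=\overline{f(\bar x)}$. Norms of forms are $L^2$ norms for the Euclidean metric, $\|u\|_Y$ is the norm over a subset $Y$, and norms of linear maps are operator norms. The symbol $\lesssim$ denotes an inequality up to a constant independent of $\tau$. A quantity is \emph{negligible} if it is $O(\tau^{-k})$ for every $k$ as $\tau\to\infty$. Estimates for harmonic forms are always uniform over forms of norm $1$.

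\section{Definitions and preliminary results}\label{sec:prelim}

Let $\widehat\Omega^p$ be the space of formal holomorphic $p$-forms at $0\in\C^n$, and put
$$
\Omega_f=\widehat\Omega^n/df\wedge\widehat\Omega^{n-1},\qquad
\cH=\widehat\Omega^n[[b]]\big/(df\wedge{}-b\,d)\,\widehat\Omega^{n-1}[[b]].
$$
The module $\cH$ is the completed \emph{Brieskorn lattice}. It is free of rank $\mu$ over $\C[[b]]$, and $\cH/b\cH=\Omega_f$. The class of a form in $\cH/b^M\cH$ depends on finitely many of its Taylor coefficients. An operator $a$ on $\cH$ is defined by
$$
a(b^k[\omega])=b^k[f\omega]+k\,b^{k+1}[\omega],\qquad \omega\in\widehat\Omega^n .
$$
In terms of the Gauss--Manin connection, $a=t$ and $b=\partial_t^{-1}$. By the regularity and monodromy theorems, for each $\beta\in\R$ there is a unique $\C[[b]]$-lattice $V^\beta\subset\cH[b^{-1}]$ which is stable under $b^{-1}a$ and such that the eigenvalues of $b^{-1}a$ on $V^\beta/bV^\beta$ lie in $[\beta,\beta+1)$. One has $V^{\beta+1}=bV^\beta$.

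\begin{defn}\label{def:sp}\rm
The \emph{spectrum} $\Sp(f)$ is the list $\alpha_1\le\dots\le\alpha_\mu$ such that, for every $\beta$, the number of indices $j$ with $\alpha_j\ge\beta$ is the dimension of the image of $V^\beta\cap\cH$ in $\Omega_f$.
\end{defn}

For these facts, and for the agreement with the Hodge-theoretic definition, see \cite{SS} and \cite{He02}. It follows from the definition that $\Sp(f)$ is unchanged by a holomorphic change of coordinates, by multiplication of $f$ by a nonzero constant, and by passage to $\bar f$. We also use that $\mu$ depends only on the embedded topological type of $V(f)$ \cite{Le}.

We call a polynomial \emph{admissible} if it vanishes at $0$, has a critical point there, and its homogeneous part of top degree has an isolated critical point. Such a polynomial $F$ satisfies $|dF(x)|\gtrsim|x|^{\deg F-1}$ for large $|x|$, so it has finitely many critical points. By finite determinacy, for large $k$ the admissible polynomial $j^kf+\sum_i x_i^{k+1}$ is obtained from $f$ by a holomorphic change of coordinates tangent to the identity.

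We need two further standard facts.

\begin{lem}\label{lem:ode}
Let $L(s)$, $s\ge0$, be a continuous family of endomorphisms of a finite-dimensional Hermitian space, converging to a self-adjoint $L_\infty$. Consider the solutions of $\dot x=-Lx$ with $\limsup s^{-1}\log|x(s)|\le-\beta$. As $s\to\infty$, the space of their values at time $s$ converges to the sum of the eigenspaces of $L_\infty$ with eigenvalues $\ge\beta$.
\end{lem}

This is the roughness theorem for exponential dichotomies \cite[Lecture 4]{Co}, applied to $L-\beta'$ for all $\beta'$ slightly smaller than $\beta$.

\begin{lem}\label{lem:polar}
Let $Z$ be an irreducible complex affine variety, and let $\Phi(z,w)$ be a polynomial in $z$ and $\bar w$. If $\Phi(z,z)=0$ for all $z\in Z$, then $\Phi=0$ on $Z\times Z$.
\end{lem}

\begin{proof}
In a chart at a smooth point of $Z$, the Taylor coefficients of $\Phi$ in $(z,\bar w)$ are those of $\Phi(z,z)$ in $(z,\bar z)$. Thus $\Phi$ vanishes on an open subset of $Z\times Z$, and hence everywhere by irreducibility.
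\end{proof}

\section{Harmonic forms of the Witten Laplacian}\label{sec:witten}

In this section and the next, $F$ is an admissible polynomial with critical set $\Sigma$. For $\tau\ge1$ put $W=\tau F$ and $\eta=dW$. On the space $\cS$ of complex differential forms on $\C^n$ with Schwartz coefficients, consider
$$
D=\bar\partial+\eta\wedge,\qquad D'=\partial+\bar\eta\wedge,\qquad
d_W=D+D'=e^{-2\re W}\,d\,e^{2\re W}.
$$
The operators $D$ and $D'$ anticommute and have square zero. The K\"ahler identities hold for them (see \cite[Section 1]{Si} and \cite{Fa,LW}), and give
\begin{equation}\label{eq:kahler}
\Delta:=DD^*+D^*D=D'D'^*+D'^*D',\qquad D'D^*+D^*D'=0 .
\end{equation}
In particular $d_Wd_W^*+d_W^*d_W=2\Delta$. This is the Witten Laplacian of $2\re W$. It is the sum of the Euclidean Laplacian, the potential $|d(2\re W)|^2$, and a matrix potential of size $\lesssim\tau(1+|x|)^{\deg F-2}$.

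The total potential is polynomial and grows like $|x|^{2\deg F-2}$. Hence $\Delta$ is essentially self-adjoint with compact resolvent, and every $L^2$ form $u$ with $\Delta u\in\cS$ belongs to $\cS$. Let $H=\ker\Delta$, let $P$ be the orthogonal projection onto $H$, and let $\Gamma$ be the Green operator. Then $\Gamma$ preserves $\cS$ and commutes with $D$, $D'$ and their adjoints, and the Hodge decomposition holds for $D$, $D'$ and $d_W$. We add a subscript $\tau$ when needed.

Let $N$ be the operator which multiplies a form of type $(p,q)$ by $q$. Thus $0\le N\le n$, and
\begin{equation}\label{eq:scale}
D_\tau=\tau\cdot\tau^{-N}D_1\tau^{N}.
\end{equation}

For a smooth form $u$ and $p\in\Sigma$, let $\rho_p(u)$ be the formal holomorphic form obtained from the Taylor series of $u$ at $p$ by setting $\bar x-\bar p=0$ and $d\bar x=0$. Write $\rho=\rho_0$. Then
\begin{equation}\label{eq:rho}
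\rho(Du)=\eta\wedge\rho(u),\qquad \rho(D'u)=d\rho(u),\qquad \rho(Nu)=\rho(\overline Wu)=0 .
\end{equation}
For an $n$-form $u$, let $\sigma(u)\in\bigoplus_{p\in\Sigma}\Omega_{F,p}$ be the collection of the classes of the $\rho_p(u)$, where $\Omega_{F,p}$ is the analogue of $\Omega_F$ at $p$. We fix a norm on this space.

\begin{lem}\label{lem:hodge}
The following hold.
\begin{enumerate}[(i)]
\item The space $H$ consists of $n$-forms, and $\sigma:H\to\bigoplus_p\Omega_{F,p}$ is an isomorphism. Moreover, $\sigma(Pu)=\sigma(u)$ for every $D$-closed $n$-form $u\in\cS$.
\item For $u\in H$ we have $\tau^{-n}|\sigma(u)|\lesssim\|u\|\lesssim|\sigma(u)|$.
\item The nonzero eigenvalues of $\Delta$ are $\gtrsim\tau^{-2n}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By the Dolbeault lemma, the complex of all smooth forms with differential $D$ computes the hypercohomology of the holomorphic Koszul complex $(\Omega^\bullet,\eta\wedge)$. The latter is a resolution of $\bigoplus_p\Omega_{F,p}$, placed in degree $n$, and the resulting isomorphism is induced by $\sigma$.

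It remains to pass to $\cS$. Outside $\Sigma$, let $\iota$ be contraction with the vector field $\sum_i\overline{\partial_iW}\,\partial_i\big/\sum_i|\partial_iW|^2$. With graded commutators, $[D,\iota]=1+[\bar\partial,\iota]$, and the last term is nilpotent of order zero. So $\iota'=\iota\,[D,\iota]^{-1}$ satisfies $[D,\iota']=1$. Take a compactly supported smooth function $\zeta$ equal to $1$ near $\Sigma$. The operator $(1-\zeta)\iota'$ preserves $\cS$, and $1-[D,(1-\zeta)\iota']$ takes all smooth forms to compactly supported ones. Hence the two complexes have the same cohomology, which is $H$ by the Hodge decomposition.

(ii) A harmonic form has the least norm among the $D$-closed forms with the same $\sigma$. By \eqref{eq:scale}, the map $v\mapsto\tau^Nv$ is a bijection from $D_\tau$-closed forms to $D_1$-closed forms. It preserves $\sigma$, and $\|v\|\le\|\tau^Nv\|\le\tau^n\|v\|$.

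(iii) Again by \eqref{eq:scale},
$$
\|D_\tau v\|\ge\tau^{-n}\|D_1\tau^Nv\|\gtrsim\tau^{-n}\dist(\tau^Nv,\ker D_1)\ge\tau^{-n}\dist(v,\ker D_\tau).
$$
The nonzero eigenvalues of $\Delta$ are those of $D^*D$, so the bound follows.
\end{proof}

Let $H^0\subset H$ be the subspace corresponding under $\sigma$ to the summand $\Omega_{F,0}$. Its dimension is $\mu$. Let $H^1$ be its orthogonal complement in $H$.

\begin{lem}\label{lem:loc}
Let $0\le\chi\le1$ be a smooth function, equal to $1$ near $0$, whose support is compact and meets $\Sigma$ only at $0$.
\begin{enumerate}[(i)]
\item For $u\in H^0$ and every $k$, the form $(1+|x|)^k(1-\chi)u$ is negligible.
\item For $u\in H^1$, the form $\chi u$ and each coefficient of $\rho(u)$ are negligible.
\item For $u\in H^0$, the components in $H^1$ of $Nu$, $Wu$ and $\overline Wu$ are negligible.
\end{enumerate}
\end{lem}

\begin{proof}
Let $u\in H$, and let $Y$ be a closed set disjoint from $\Sigma$. Choose a smooth function $\zeta_0$ which vanishes near $\Sigma$ and equals $1$ on $Y$ and near infinity, and put $\zeta=\zeta_0(1+|x|^2)^{k/2}$. On $\supp\zeta$ the potential is $\gtrsim\tau^2$ for large $\tau$. Therefore
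$$
\tau^2\|\zeta u\|^2\lesssim\langle2\Delta(\zeta u),\zeta u\rangle=\int|d\zeta|^2|u|^2 .
$$
This gives $\|(1+|x|)^ku\|_Y\lesssim\tau^{-1}\|(1+|x|)^{k-1}u\|_{\supp\zeta}$ for every integer $k$. By iteration,
\begin{equation}\label{eq:agmon}
\|(1+|x|)^ku\|_Y\ \text{ is negligible.}
\end{equation}

We also recall a consequence of the interior elliptic estimates. If $\Delta v=0$ on a fixed ball $Y$, then each Taylor coefficient of $v$ at the centre is bounded by $\|v\|_Y$ times a polynomial in $\tau$.

For $p\in\Sigma$ choose a cut-off function $\chi_p$ at $p$ of the same kind as $\chi_0=\chi$. By \eqref{eq:agmon}, $D(\chi_pu)$ and $D^*(\chi_pu)$ are negligible. By Lemma \ref{lem:hodge}(iii), so is $\chi_pu-P(\chi_pu)$. This difference is annihilated by $\Delta$ near $\Sigma$, so its Taylor coefficients at the points of $\Sigma$ are negligible. Thus, up to a negligible error, $\sigma(P(\chi_pu))$ is the $p$-component of $\sigma(u)$.

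If $u\in H^0$ and $p\ne0$, then Lemma \ref{lem:hodge}(ii) shows that $\chi_pu$ is negligible. With \eqref{eq:agmon} this gives (i). For any $u\in H$, the same lemma shows that $\dist(\chi u,H^0)$ is negligible. For $u\in H^1$ it follows that $\|\chi u\|^2\le\langle\chi u,u\rangle$ is negligible, and the elliptic estimates complete (ii). To obtain (iii), insert $1=\chi+(1-\chi)$ in the scalar products with elements of $H^1$.
\end{proof}

\section{The spectrum via harmonic forms}\label{sec:spectrum}

Let $P^0$ be the orthogonal projection onto $H^0$. We define endomorphisms of $H^0$ by
$$
Qu=P^0(Nu),\qquad Cu=P^0(Wu).
$$
The operator $Q$ is self-adjoint with eigenvalues in $[0,n]$, and $C^*u=P^0(\overline Wu)$. By Lemma \ref{lem:hodge}, we have $Cu=P(Wu)$ and $\sigma(Cu)=W\sigma(u)$. Applying Lemma \ref{lem:loc}(i) with $\supp\chi$ arbitrarily small gives
\begin{equation}\label{eq:Csmall}
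\|C\|=o(\tau).
\end{equation}
The aim of this section is the following result.

\begin{thm}\label{thm:formula}
As $\tau\to\infty$, we have $\|C\|\to0$, and the eigenvalues of $Q$ converge to the spectral numbers of the germ of $F$ at $0$.
\end{thm}

We have $[N,D]=\bar\partial$ and $[N,D']=\bar\eta\wedge$. Hence every $u\in H$ satisfies
\begin{equation}\label{eq:ids}
\begin{gathered}
D(Nu)=D'(Wu)=\eta\wedge u,\qquad -D'(Nu)=D(\overline Wu)=\bar\eta\wedge u,\\
D(Wu)=D'(\overline Wu)=0 .
\end{gathered}
\end{equation}
Put $s=\log\tau$, and denote $\partial/\partial s$ by a dot.

\begin{lem}\label{lem:frame}
There is a smooth family of isometries $J_s:H^0_1\to H^0_\tau$ such that each family $e=J_se_0$ satisfies $\dot e\in\cS$ and $P(\dot e+Ne)=Qe$.
\end{lem}

\begin{proof}
In $L^2$ we have $\im D_\tau=\tau^{-N}\im D_1$, so the orthogonal projection $\Pi_s$ onto this closed subspace depends smoothly on $s$. For $u_0\in H^0_1$ put $u=I_su_0:=(1-\Pi_s)\tau^{-N}u_0$. This is the element of $H^0_\tau$ with $\sigma(u)=\sigma(u_0)$. By ellipticity it is smooth in $(s,x)$, and $\Delta\dot u=-\dot\Delta u$ shows that $\dot u\in\cS$.

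Differentiating $Du=0$ gives $D\dot u=-\eta\wedge u$. So $\dot u+Nu$ is $D$-closed by \eqref{eq:ids}. As $\sigma(\dot u+Nu)=0$, we get $P(\dot u+Nu)=0$.

Now let $U_s$ solve $\dot U=(I_s^{-1}QI_s)U$ with $U_0=1$, and put $J_s=I_sU_s$. Then $P(\dot e+Ne)=Qe$. In particular $P^0\dot e=0$, so $J_s$ is an isometry.
\end{proof}

From now on we identify the spaces $H^0_\tau$ by means of $J_s$. Fix $M\ge1$, let $\cH$ be the Brieskorn lattice of $F$ at $0$, and define
$$
R_s:H^0\otimes\C[\lambda]/(\lambda^M)\longrightarrow\cH_M:=\cH/b^M\cH,\qquad
R_s(\lambda^ke)=(\tau b)^k[\rho(e)] .
$$
This map is block triangular, with diagonal blocks $\tau^k\sigma$. By Lemma \ref{lem:hodge}(ii) and the elliptic estimates, it is invertible, and both $R_s$ and $R_s^{-1}$ are bounded by polynomials in $\tau$. Let $K=\lambda\partial_\lambda$.

\begin{lem}\label{lem:lax}
Put $\cA=\tau R_s^{-1}aR_s$ and $\cL=R_s^{-1}\dot R_s$. Up to negligible errors,
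$$
\cA=C+\lambda(Q+K)-\lambda^2C^*,\qquad \cL=Q+K-2\lambda C^* .
$$
Modulo $\lambda$ there is no error.
\end{lem}

\begin{proof}
Let $D_\lambda=D-\lambda D'$. By \eqref{eq:kahler}, $D_\lambda D^*+D^*D_\lambda=\Delta$. So an $n$-form $y\in\cS[\lambda]$ with $D_\lambda y=0$ satisfies $y-Py=D_\lambda D^*\Gamma y$. When $\lambda=\tau b$, formula \eqref{eq:rho} gives $\rho D_\lambda=\tau(dF\wedge{}-b\,d)\rho$. Hence $[\rho(y)]=[\rho(Py)]$ in $\cH$.

Let $e$ be as in Lemma \ref{lem:frame}. We have $D\dot e=-\eta\wedge e$ and $D'\dot e=-\bar\eta\wedge e$. Together with \eqref{eq:ids}, this shows that the forms
$$
We+\lambda Ne-\lambda^2\overline We\qquad\text{and}\qquad\dot e+Ne-2\lambda\overline We
$$
are $D_\lambda$-closed. Using \eqref{eq:rho}, we obtain
\begin{align*}
\tau a[\rho(e)]&=\big[\rho\big(Ce+\lambda P(Ne)-\lambda^2P(\overline We)\big)\big],\\
[\rho(\dot e)]&=\big[\rho\big(Qe-2\lambda P(\overline We)\big)\big].
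\end{align*}
By Lemma \ref{lem:loc}, replacing $P$ by $P^0$ causes a negligible error. The terms with $K$ come from the relation $ab^k=b^ka+kb^{k+1}$ and from differentiating $\tau^k$.
\end{proof}

\begin{lem}\label{lem:conv}
As $s\to\infty$, $C$ tends to $0$ and $Q$ tends to a self-adjoint operator $Q_\infty$.
\end{lem}

\begin{proof}
Take $M=2$. Since $a$ does not depend on $s$, we have $\dot\cA=\cA+[\cA,\cL]$. Let $\widetilde Q$ be the block of $\cA$ from degree $0$ to degree $1$ in $\lambda$, so that $\widetilde Q-Q$ is negligible. Comparing blocks gives the $tt^*$ equations of \cite{CV} in the form
$$
\dot C=C+[C,Q],\qquad \dot{\widetilde Q}=2[C^*,C]+\text{negligible}.
$$
Put $X=\tr(CC^*)$, $Y=\re\tr(\widetilde Q^2)$ and $Z=2X-Y$. The function $Y$ is bounded, and is nonnegative up to a negligible error. We have
$$
\dot X=2X+2\tr(Q[C^*,C]),\qquad \dot Y=4\tr(Q[C^*,C])+\text{negligible}.
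$$
Therefore
\begin{equation}\label{eq:Z}
\dot Z=4X+\text{negligible}.
\end{equation}
As $4X=2Z+2Y$, it follows that $\dot Z\ge2Z-1$ for large $s$. If $Z(s_0)\ge1$ for some large $s_0$, then $Z\gtrsim e^{2s}=\tau^2$, which contradicts \eqref{eq:Csmall}. So $Z$ is bounded above.

By \eqref{eq:Z}, $X$ is integrable on $[0,\infty)$ and $Z$ converges. Then $\dot{\widetilde Q}$ is integrable, so $Q$ and $Y$ converge. Finally, $X=(Z+Y)/2$ is convergent and integrable, and hence tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
It remains to find the eigenvalues of $Q_\infty$. By Lemmas \ref{lem:lax} and \ref{lem:conv},
$$
\cL\to\cL_\infty:=Q_\infty+K,\qquad \cA\to\lambda\cL_\infty .
$$
For fixed $v\in\cH_M$, the vector $x=R_s^{-1}v$ solves $\dot x=-\cL x$. Let $U^\beta_M$ be the space of those $v$ for which $\limsup s^{-1}\log|x(s)|\le-\beta$. By Lemma \ref{lem:ode}, $R_s^{-1}U^\beta_M$ converges to the sum of the eigenspaces of $\cL_\infty$ with eigenvalues $\ge\beta$.

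For $M'\ge M$, the projection $\cH_{M'}\to\cH_M$ maps $U^\beta_{M'}$ into $U^\beta_M$. This map is onto, since it is onto for the limit spaces. If $M\ge\beta$, the two subspaces have the same codimension, so the first is the preimage of the second. Thus the preimage $U^\beta\subset\cH$ of $U^\beta_M$ is independent of $M\ge\beta$, and its image in every $\cH_M$ is $U^\beta_M$. In particular, $U^\beta\supset b^M\cH$ when $M\ge\beta$, and $U^\beta\subset b^M\cH$ when $\beta\ge n+M$. Taking $M=1$, we find that
\begin{equation}\label{eq:count}
\dim\big(\text{image of }U^\beta\text{ in }\Omega_F\big)=\#\{\text{eigenvalues of }Q_\infty\text{ which are}\ge\beta\}.
\end{equation}

We have $R_s^{-1}av=\tau^{-1}\cA x$ and $R_s^{-1}bv=\tau^{-1}\lambda x$. So $a$ and $b$ map $U^\beta$ into $U^{\beta+1}$. Take $M>\beta+1$, and use $R_s$ to identify $\Gr_U^\beta$ with the orthogonal complement of $R_s^{-1}U_M^{>\beta}$ in $R_s^{-1}U_M^\beta$. This complement converges to the $\beta$-eigenspace of $\cL_\infty$. Under these identifications, the maps
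$$
\tau a,\ \tau b:\Gr_U^\beta\longrightarrow\Gr_U^{\beta+1}
$$
converge to $\beta\lambda$ and $\lambda$ respectively.

Multiplication by $\lambda$ from the $\beta$-eigenspace of $\cL_\infty$ to the $(\beta+1)$-eigenspace is injective, and it is bijective if $\beta\ge n$. So the same is true of $b:\Gr_U^\beta\to\Gr_U^{\beta+1}$. For $\beta\ge n$, the fixed endomorphism $b^{-1}a$ of $\Gr_U^\beta$ has conjugates converging to the scalar $\beta$. Hence $\beta$ is its only eigenvalue.

It follows that, for $\beta\ge n$, the lattice $U^\beta$ satisfies $bU^\beta=U^{\beta+1}$ and has the properties which characterize $V^\beta$. So $U^\beta=V^\beta$. For arbitrary $\beta$, the injectivity of $b$ on the graded pieces shows that an element $v\in\cH$ lies in $U^\beta$ if and only if $b^kv\in U^{\beta+k}$. Taking $k$ large gives $U^\beta=V^\beta\cap\cH$. The theorem now follows from \eqref{eq:count} and Definition \ref{def:sp}.
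\end{proof}

We deduce a decay estimate. It will allow us to treat maps which preserve the function only to leading order.

\begin{lem}\label{lem:exp}
For large $\tau$, every $u\in H^0$ of norm $1$ satisfies $\|W^ku\|\le k!\,(n+1)^k$ for all $k\ge0$. Consequently, for $0\le\delta<1/(n+1)$,
$$
\big\|(e^{\delta|W|}-1)u\big\|\le\frac{(n+1)\delta}{1-(n+1)\delta}.
$$
\end{lem}

\begin{proof}
Put $u_k=W^ku$. This form is $D$-closed, so $Pu_k=C^ku$ by Lemma \ref{lem:hodge}(i). Multiplication by $W$ commutes with $D$ and with $D'^*$. Thus $D'^*u_k=0$, and by \eqref{eq:ids},
$$
D'u_k=kW^{k-1}\eta\wedge u=kD(Nu_{k-1}).
$$
Hence $u_k-Pu_k=\Gamma\Delta u_k=k\,\Gamma D'^*D(Nu_{k-1})$. By \eqref{eq:kahler}, the operator $\Gamma D'^*D=(D'^*\Gamma^{1/2})(D\Gamma^{1/2})$ has norm at most $1$. As soon as $\|C\|\le1$, we obtain $\|u_k\|\le1+kn\|u_{k-1}\|$. The first assertion follows by induction, and the second by expanding the exponential.
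\end{proof}

\section{Lipschitz stability of the spectrum}\label{sec:lip}

In this section we compare the harmonic forms of two germs. As in the Hodge theory of Lipschitz manifolds \cite{Te}, we use that a bi-Lipschitz map acts on $L^2$ forms and commutes with $d$. We write $\varphi'$ for the derivative of $\varphi$, which exists almost everywhere.

\begin{thm}\label{thm:lip}
Let $\varphi:(\C^n,0)\to(\C^n,0)$ be a bi-Lipschitz homeomorphism germ such that
\begin{enumerate}[(i)]
\item $g\circ\varphi-f=o(|f|)$ as $x\to0$;
\item $\dist(\varphi'(x),U(n))\le1/(4n^2)$ for almost every $x$ near $0$.
\end{enumerate}
Then $\Sp(f)=\Sp(g)$.
\end{thm}

\begin{proof}
By (i), $\varphi$ maps $V(f)$ onto $V(g)$, so the Milnor numbers agree. Put
$$
\kappa=\Big(\frac{1+\varepsilon}{1-\varepsilon}\Big)^n-1 .
$$
For $\varepsilon=1/(4n^2)$ we have $\kappa\le e^y-1\le y+y^2$, where $y=2n\varepsilon/(1-\varepsilon)\le8/(15n)$. Thus $n\kappa<0.68$. We may therefore fix $\varepsilon$ slightly larger than $1/(4n^2)$ such that
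\begin{equation}\label{eq:kappa}
\sqrt2\,n\kappa<1 .
\end{equation}
After coordinate changes tangent to the identity, $f$ and $g$ become admissible polynomials $F$ and $G$. Condition (i) is preserved, and (ii) holds with the bound $\varepsilon$. We mark the objects of Sections \ref{sec:witten} and \ref{sec:spectrum} by $F$ or $G$ when necessary.

For $\theta\in[0,2\pi]$, and for either polynomial, put $\psi_\theta=2\re(e^{i\theta}W)$ and $d_\theta=e^{-\psi_\theta}d\,e^{\psi_\theta}$. All estimates below are uniform in $\theta$. By (i), the function $h_\theta=\psi^G_\theta\circ\varphi-\psi^F_\theta$ satisfies
$$
|h_\theta|\le\delta(x)\,\tau\min(|F|,|G\circ\varphi|),\qquad\text{where }\delta(x)\to0\text{ as }x\to0 .
$$
Fix $\chi$ as in Lemma \ref{lem:loc}, with support so small that $\delta\le1/(4(n+1))$ and $\dist(\varphi',U(n))\le\varepsilon$ on it.

Let $u\in H^0_F$ and $v\in H^0_G$ have norm $1$. By Lemma \ref{lem:exp}, the forms $e^{2|h_\theta|}u$ and $e^{2|h_\theta|}\varphi^*v$ have bounded norms on $\supp\chi$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:loc}(i),
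\begin{equation}\label{eq:tail}
\|e^{|h_\theta|}u\|_Y\ \text{ and }\ \|e^{|h_\theta|}\varphi^*v\|_Y\ \text{ are negligible for compact }Y\subset\supp\chi\setminus\{0\}.
\end{equation}
On a small neighbourhood of $0$, Lemma \ref{lem:exp} applies with an arbitrarily small $\delta$. Hence
\begin{equation}\label{eq:weight}
\|(e^{|h_\theta|}-1)\varphi^*v\|_{\supp\chi}\longrightarrow0 .
\end{equation}
For a smooth form $w$ define $T_\theta w=\chi e^{h_\theta}\varphi^*w$. In the sense of distributions,
\begin{equation}\label{eq:chain}
d^F_\theta T_\theta w-T_\theta d^G_\theta w=d\chi\wedge e^{h_\theta}\varphi^*w .
\end{equation}

For $\omega\in\R/\Z$, let $H^0[\omega]$ be the sum of the eigenspaces of $Q_\infty$ with eigenvalues in the class $\omega$. As before, it is regarded as a subspace of $H^0_\tau$ through $J_s$.

\textbf{Claim 1:} If $v\in H^0_G[\omega]$, $u\in H^0_F[\omega']$ and $\omega\ne\omega'$, then $\langle T_0v,u\rangle\to0$.

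We may assume that $Q_\infty v=\beta v$ and $Q_\infty u=\alpha u$. The operator $D'$ associated with $e^{i\theta}W$ is $e^{-i\theta N}D'e^{i\theta N}$. So the Laplacian of $d_\theta$ is $2e^{-i\theta N}\Delta e^{i\theta N}$, and the forms
$$
v_\theta=e^{i\theta(\beta-N)}v,\qquad u_\theta=e^{i\theta(\alpha-N)}u
$$
are harmonic for $d^G_\theta$ and $d^F_\theta$ respectively. They have the same pointwise norms as $v$ and $u$, so \eqref{eq:tail} applies to them.

Differentiate $d(e^{\psi^G_\theta}v_\theta)=0$ and $d^*(e^{-\psi^F_\theta}u_\theta)=0$ with respect to $\theta$. The Hodge decomposition then gives
$$
\partial_\theta v_\theta+(\partial_\theta\psi^G_\theta)v_\theta=d^G_\theta w_1+r_1,\qquad
\partial_\theta u_\theta-(\partial_\theta\psi^F_\theta)u_\theta=(d^F_\theta)^*w_2+r_2,
$$
where $r_1,r_2$ are harmonic and $w_1,w_2\in\cS$. By Lemma \ref{lem:hodge}(iii), we can take $\|w_1\|$ and $\|w_2\|$ bounded by a polynomial in $\tau$. By Lemmas \ref{lem:loc}(iii) and \ref{lem:conv},
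$$
\|r_1\|=\big\|P\big((\beta-N+e^{i\theta}W-e^{-i\theta}\overline W)v\big)\big\|\longrightarrow0 ,
$$
and in the same way $\|r_2\|\to0$.

Consider
$$
I(\theta)=\langle T_\theta v_\theta,u_\theta\rangle=\big\langle\chi\varphi^*(e^{\psi^G_\theta}v_\theta),\,e^{-\psi^F_\theta}u_\theta\big\rangle .
$$
Its derivative is
$$
\langle T_\theta d^G_\theta w_1,u_\theta\rangle+\langle T_\theta v_\theta,(d^F_\theta)^*w_2\rangle+\langle T_\theta r_1,u_\theta\rangle+\langle T_\theta v_\theta,r_2\rangle .
$$
By \eqref{eq:chain} and the harmonicity of $u_\theta$ and $v_\theta$, the first two terms reduce to integrals over $\supp d\chi$. These are negligible by \eqref{eq:tail}. The last two terms are $O(\|r_1\|+\|r_2\|)$. Thus $I(2\pi)-I(0)\to0$. On the other hand, $I(2\pi)=e^{2\pi i(\beta-\alpha)}I(0)$. As $\beta-\alpha\notin\Z$, the claim follows.

Now write $\varphi'(x)=U(x)(1+X(x))$, where $U(x)\in U(n)$ is measurable and $\|X(x)\|\le\varepsilon$. Let $j(x)=\det_\R(1+X(x))$. For $v\in H^0_G$ define
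$$
\hat v(x)=\chi(x)\,j(x)^{1/2}\,U(x)^*\big(v(\varphi(x))\big),
$$
where $U(x)^*$ denotes the pull-back of alternating forms. This pull-back is unitary and commutes with $N$ and with the Hodge star. By the change of variables formula and Lemma \ref{lem:loc}(i), for $\|v\|=1$ we have
\begin{equation}\label{eq:hat}
\|\hat v\|=1+o(1),\qquad\langle N\hat v,\hat v\rangle=\langle Q_\infty v,v\rangle+o(1).
\end{equation}

\textbf{Claim 2:} If $v\in H^0_G[\omega]$ has norm $1$, then $\dist(\hat v,H^0_F[\omega])\le\sqrt2\,\kappa+o(1)$.

On $n$-forms, the pointwise operator $S=j^{-1/2}(1+X)^*$ satisfies
$$
\|S-1\|\le(1-\varepsilon)^{-n}\big((1+\varepsilon)^n-1\big)+(1-\varepsilon)^{-n}-1=\kappa .
$$
Consider the two forms
$$
\xi=T_0v=e^{h_0}S\hat v,\qquad
\xi'=\chi e^{-h_0}*^{-1}\varphi^*(*v)=e^{-h_0}*^{-1}S*\hat v .
$$
By \eqref{eq:weight}, both are within $\kappa+o(1)$ of $\hat v$. We use the orthogonal decomposition
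$$
L^2=\im d^F_0\ \oplus\ \im(d^F_0)^*\ \oplus\ H^1_F\ \oplus\ \bigoplus_{\omega'}H^0_F[\omega'] .
$$

The form $d^F_0\xi$ is negligible by \eqref{eq:tail} and \eqref{eq:chain}. By Lemma \ref{lem:hodge}(iii), so is the component of $\xi$ in $\im(d^F_0)^*$. Its component in $H^1_F$ is negligible by Lemma \ref{lem:loc}(ii), and its components in $H^0_F[\omega']$ for $\omega'\ne\omega$ tend to $0$ by Claim 1. So the projection of $\hat v$ onto the sum of all these spaces has norm at most $\kappa+o(1)$.

Since $e^{-\psi^G_0}*v$ is closed, we have $(d^F_0)^*\xi'=\pm*\big(d\chi\wedge e^{-h_0}\varphi^*(*v)\big)$, which is negligible too. So the component of $\xi'$ in $\im d^F_0$ is negligible, and that of $\hat v$ has norm at most $\kappa+o(1)$. This proves the claim.

Let $\Phi v$ be the orthogonal projection of $\hat v$ onto $H^0_F[\omega]$. By Claim 2 and \eqref{eq:kappa}, the linear map $\Phi:H^0_G[\omega]\to H^0_F[\omega]$ is injective for large $\tau$. This holds for every $\omega$, and the Milnor numbers agree, so $\Phi$ is bijective.

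If two unit vectors make an angle $t$, the difference of the orthogonal projections onto them has trace $0$ and trace norm $2\sin t$. Since $\|N-n/2\|\le n/2$, the mean values of $N$ on these vectors differ by at most $n\sin t$. Therefore Claim 2 and \eqref{eq:hat} give
$$
\left|\frac{\langle Q^F_\infty\Phi v,\Phi v\rangle}{\|\Phi v\|^2}-\frac{\langle Q^G_\infty v,v\rangle}{\|v\|^2}\right|\le\sqrt2\,n\kappa+o(1).
$$
List the eigenvalues of $Q^F_\infty$ and of $Q^G_\infty$ in the class $\omega$ in increasing order. By the min-max principle and \eqref{eq:kappa}, corresponding entries differ by less than $1$. They are congruent modulo $\Z$, so they are equal. Theorem \ref{thm:formula} completes the proof.
\end{proof}

\section{Diffeomorphisms between hypersurfaces}\label{sec:c1}

In this section $n\ge3$, and $\varphi$ is a $C^1$ diffeomorphism germ of $(\C^n,0)$ with $\varphi(V(f))=V(g)$. Write
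$$
A=\varphi'(0)=B+E,\qquad A^{-1}=B'+E',
$$
where $B,B'$ are complex linear and $E,E'$ are antilinear. We will prove the following.

\begin{prop}\label{prop:c1}
After replacing $(g,\varphi)$ by $(\bar g,\overline{\varphi(\cdot)})$ if necessary, we have:
\begin{enumerate}[(i)]
\item there is a constant $c\ne0$ such that $g\circ\varphi-cf=o(|f|)$ as $x\to0$;
\item $B$ is invertible and $B^{-1}E$ is nilpotent.
\end{enumerate}
\end{prop}

We will repeatedly separate the linear and antilinear parts of a map on an irreducible variety by means of Lemma \ref{lem:polar}. This kind of argument goes back to Ephraim \cite{Ep1,Ep2}.

Let $\Lambda_f\subset(\C^n)^*$ be the union of the limits of the lines $\C\,df(x)$, as $x\in V(f)\setminus\{0\}$ tends to $0$. Its projectivization is the exceptional divisor of the blowing-up of the Jacobian ideal in $V(f)$. It therefore has pure dimension $n-2\ge1$. It is connected by Zariski's main theorem, because $V(f)$ is normal.

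\begin{lem}\label{lem:sign}
Either $\ell\circ E=0$ for all $\ell\in\Lambda_g$, or $\ell\circ B=0$ for all $\ell\in\Lambda_g$.
\end{lem}

\begin{proof}
For $0\ne\ell\in\Lambda_g$, the kernel of $\ell\circ A$ is a limit of tangent spaces of $V(f)$, so it is a complex hyperplane. The complex linear forms $\ell\circ B$ and $\overline{\ell\circ E}$ both vanish on it, so their exterior product is zero. Let $Z$ be an irreducible component of $\Lambda_g$. By Lemma \ref{lem:polar},
$$
(\ell\circ B)\wedge\overline{\ell'\circ E}=0\qquad\text{for all }\ell,\ell'\in Z .
$$
If neither factor vanishes identically, all these forms are multiples of a single one. Then $\ker(\ell\circ A)$ does not depend on $\ell\in Z\setminus\{0\}$, so $Z$ is a line. This is impossible.

Thus one of the two alternatives holds on each component. They cannot both hold at a nonzero $\ell$, since $A$ is invertible. We conclude by connectedness.
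\end{proof}

Complex conjugation in the target exchanges the two alternatives, so we may assume the first. Then $\ell\mapsto\ell\circ A$ is a bijection from $\Lambda_g$ to $\Lambda_f$, and
\begin{equation}\label{eq:sign}
\ell\circ E=0\quad\text{for }\ell\in\Lambda_g,\qquad\ell\circ E'=0\quad\text{for }\ell\in\Lambda_f .
\end{equation}

\begin{lem}\label{lem:limit}
Let $x_i\to0$ and $r_i\to0^+$. Suppose that, after multiplication by suitable constants, the functions $y\mapsto f(x_i+r_iy)$ and $y\mapsto g(\varphi(x_i)+r_iy)$ converge locally uniformly to nonzero polynomials $p$ and $\tilde p$. Then $p$ is invariant under translations by $\im E'$, and $\tilde p\circ A$ is a nonzero constant multiple of $p$.
\end{lem}

\begin{proof}
Let $v\in\im E$. By \eqref{eq:sign}, $|dg(v)|=o(|dg|)$ on $V(g)$ near $0$. By the Poincar\'e--Lelong formula, the positive measure $\partial_v\bar\partial_v\log|g|$ equals the measure $\sum_k\partial_k\bar\partial_k\log|g|$ multiplied by $|dg(v)|^2/\sum_k|\partial_kg|^2$, and both are carried by $V(g)$. The logarithms of the moduli of the rescaled functions converge to $\log|\tilde p|$ in $L^1_{\rm loc}$. It follows that $\partial_v\bar\partial_v\log|\tilde p|=0$.

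So $\tilde p$ has no zero on almost every line parallel to $v$, and hence is constant on these lines. Thus $\tilde p$ is invariant under translations by $\im E$. The same argument applies to $p$ and $\im E'$.

In particular, $\tilde p\circ A=\tilde p\circ B$ is a holomorphic polynomial. Since $\varphi$ is $C^1$, the maps $y\mapsto(\varphi(x_i+r_iy)-\varphi(x_i))/r_i$ converge to $A$ locally uniformly. By Hurwitz's theorem, $\tilde p\circ A$ and $p$ have the same zero set. It remains to compare multiplicities.

At a point of $V(f)\setminus\{0\}$ we have $d(g\circ\varphi)=c_1\,df+c_2\,\overline{df}$ for some $c_1,c_2\in\C$. By \eqref{eq:sign}, $|c_2|<|c_1|$ if the point is close to $0$. So $f$ and $g\circ\varphi$ have the same winding number along the meridians of $V(f)$, and therefore along every loop in the complement of $V(f)$ in a small ball. Passing to the limit, $p$ and $\tilde p\circ A$ have the same winding number along every loop which avoids their zeros. Hence they define the same divisor and are proportional.
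\end{proof}

Taking $x_i=0$, we see that $f$ and $g$ have the same multiplicity $m$, and that their initial forms satisfy
\begin{equation}\label{eq:initial}
g_m\circ A=cf_m\ \text{ for some }c\ne0,\qquad f_m=0\ \text{ on }\im E' .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:c1}(i)]
Let $x_i\to0$ with $f(x_i)\ne0$. It suffices to show that $g(\varphi(x_i))/f(x_i)\to c$ along a subsequence. Let $p_{i,j}$ and $\tilde p_{i,j}$ be the homogeneous parts of degree $j$ of the Taylor series of $f$ at $x_i$ and of $g$ at $\varphi(x_i)$. Using the supremum norm on the unit ball, put
$$
M_i(r)=\max_{0\le j\le m}|p_{i,j}|\,r^j,\qquad \widetilde M_i(r)=\max_{0\le j\le m}|\tilde p_{i,j}|\,r^j .
$$
The first maximum is attained at $j=0$ for small $r$, and at $j=m$ for large $r$. After passing to a subsequence, there are indices $0=j_0<\dots<j_l=m$ and radii $r_{i,1}\le\dots\le r_{i,l}$ such that $M_i(r_{i,\nu})$ is attained at both $j_{\nu-1}$ and $j_\nu$. These radii tend to $0$, because $p_{i,m}\to f_m\ne0$ and $p_{i,j}\to0$ for $j<m$.

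Fix $\nu$ and write $r=r_{i,\nu}$. The terms of degree greater than $m$ are $O(r^{m+1})$, while both maxima are bounded below by a positive multiple of $r^m$. So along a further subsequence,
$$
f(x_i+ry)/M_i(r)\qquad\text{and}\qquad g(\varphi(x_i)+ry)/\widetilde M_i(r)
$$
converge to nonzero polynomials. The first limit has nonzero homogeneous parts in degrees $j_{\nu-1}$ and $j_\nu$. By Lemma \ref{lem:limit}, there are numbers $\gamma_{i,\nu}\ne0$ such that
$$
\tilde p_{i,j}\circ A=\gamma_{i,\nu}\big(p_{i,j}+o(|p_{i,j}|)\big)\qquad\text{for }j=j_{\nu-1},\,j_\nu .
$$
Comparing the two formulas for $j=j_\nu$ gives $\gamma_{i,\nu}/\gamma_{i,\nu+1}\to1$. For $j=m$, \eqref{eq:initial} gives $\gamma_{i,l}\to c$. Hence $\gamma_{i,1}\to c$, and the formula for $j=0$ is the required statement.
\end{proof}

For the second part, we follow through $\varphi$ the region where $|df|$ is at most a given power of $|x|$, and compare leading coefficients there. Regions defined by such gradient inequalities are used in \cite{HP} and \cite[Section 3]{NRT} to construct Lipschitz moduli.

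\begin{proof}[Proof of Proposition \ref{prop:c1}(ii)]
We may assume that $c=1$. Differentiating (i) at a zero of $f$ gives
\begin{equation}\label{eq:grad}
dg(\varphi(x))\circ\varphi'(x)=df(x)+o(|df(x)|)\qquad\text{for }x\in V(f),\ x\to0 .
\end{equation}
For a rational number $q>0$, let $Z_f$ be the set of limits of sequences
$$
\big(x_i/t_i,\ df(x_i)/t_i^q\big),\qquad x_i\in V(f),\quad t_i\to0^+ .
$$
This is a weighted tangent cone of the analytic germ $\{(x,df(x)):x\in V(f)\}$. It is the image of an ordinary tangent cone under a map which raises the coordinates to suitable powers. So $Z_f$ is algebraic, and each of its irreducible components contains the origin.

The second coordinate of a point of $Z_f$ lies in $\Lambda_f$. By \eqref{eq:sign} and \eqref{eq:grad}, the map
$$
(x,\ell)\longmapsto(Ax,\ \ell\circ A^{-1})=(Bx+Ex,\ \ell\circ B')
$$
sends $Z_f$ onto $Z_g$. Apply Lemma \ref{lem:polar} to the equations of $Z_g$. We get $(Bx'+Ex,\ \ell'\circ B')\in Z_g$ whenever $(x,\ell)$ and $(x',\ell')$ lie in the same component of $Z_f$. Taking $(x',\ell')=0$ gives $(Ex,0)\in Z_g$. The same argument applies to $\varphi^{-1}$. So the complex linear map $S=E'E$ satisfies
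\begin{equation}\label{eq:S}
(x,\ell)\in Z_f\ \Longrightarrow\ (Sx,0)\in Z_f .
\end{equation}

Decompose $\C^n=Y_0\oplus Y_1$ so that $S$ is nilpotent on $Y_0$ and invertible on $Y_1$, and let $\pi_0,\pi_1$ be the projections. The algebraic set $Z_1=\{x\in Y_1:(x,0)\in Z_f\}$ satisfies $SZ_1\subset Z_1$. The descending chain $S^kZ_1$ stabilizes, so $SZ_1=Z_1$. If $(x,\ell)\in Z_f$, then $S^n\pi_1x=S^nx\in Z_1$ by \eqref{eq:S}. Therefore, for every $q$,
\begin{equation}\label{eq:proj}
(x,\ell)\in Z_f\ \Longrightarrow\ (\pi_1x,0)\in Z_f .
\end{equation}

\textbf{Claim:} $Y_1=0$.

Suppose not. Since $Y_1\subset\im E'$, formula \eqref{eq:initial} shows that $Y_1$ lies in the tangent cone of $V(f)$. So the semianalytic set $\{x\in V(f):|\pi_0x|\le|\pi_1x|\}$ accumulates at $0$, and for small $r>0$ we can define
$$
\phi(r)=\min\{|df(x)|:\ x\in V(f),\ |\pi_0x|\le|\pi_1x|=r\}.
$$
This function is subanalytic and tends to $0$. It is positive, since the critical point is isolated. Thus $\phi(r)=c_0r^q(1+o(1))$ for some $c_0>0$ and some rational $q>0$.

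Use this $q$ to define $Z_f$. The points where the minimum is attained produce an element $(x,\ell)\in Z_f$ with $|\pi_1x|=1$. By \eqref{eq:proj}, there are $y_i\in V(f)$ and $t_i\to0^+$ with $y_i/t_i\to\pi_1x$ and $|df(y_i)|=o(t_i^q)$. For large $i$ we have $|\pi_0y_i|\le|\pi_1y_i|=t_i(1+o(1))$. So $|df(y_i)|\ge c_0t_i^q(1+o(1))$, a contradiction. This proves the claim.

Thus $S$ is nilpotent. The identity $A^{-1}A=1$ reads
$$
B'B=1-S,\qquad B'E+E'B=0 .
$$
The first equation shows that $B$ is invertible. The second gives $S=-B'B(B^{-1}E)^2$. Hence $(B^{-1}E)^2=-(1-S)^{-1}S$, which is nilpotent.
\end{proof}

\section{Differential invariance of the spectrum}\label{sec:main}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $f,g:(\C^n,0)\to(\C,0)$, $n\ge2$, be holomorphic germs with isolated critical points at $0$. If there is a $C^1$ diffeomorphism germ $\varphi:(\C^n,0)\to(\C^n,0)$ with $\varphi(V(f))=V(g)$, then $\Sp(f)=\Sp(g)$.
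\end{thm}

\begin{proof}
For $n=2$ the spectrum depends only on the embedded topological type \cite{SSS}, so let $n\ge3$. Conjugating $g$ or multiplying it by a nonzero constant does not change its spectrum. We may therefore assume that Proposition \ref{prop:c1} holds with $c=1$. After replacing $g$ by $g\circ B$ and $\varphi$ by $B^{-1}\circ\varphi$, we have $\varphi'(0)=1+E$ with $E$ antilinear and nilpotent.

The kernels of the powers of $E$ are complex subspaces. Choose a complex decomposition $\C^n=\bigoplus_kY_k$ with $\ker E^k=Y_1\oplus\dots\oplus Y_k$. For $t>0$, let $L_t$ act on $Y_k$ as multiplication by $t^k$. Since $E$ maps $Y_k$ into $Y_1\oplus\dots\oplus Y_{k-1}$, we have $L_t^{-1}EL_t\to0$ as $t\to0$. Fix $t$ such that $\|L_t^{-1}EL_t\|<1/(4n^2)$.

Then $f\circ L_t$, $g\circ L_t$ and $L_t^{-1}\circ\varphi\circ L_t$ satisfy both hypotheses of Theorem \ref{thm:lip}, the second by continuity of $\varphi'$. Hence $\Sp(f)=\Sp(g)$.
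\end{proof}

The minimal exponent of $f$ is $\alpha_1$. For $n\ge3$, the geometric genus is the number of spectral numbers which are at most $1$ \cite{MS}. We obtain:

\begin{cor}
The minimal exponent, the geometric genus (for $n\ge3$), and the dimensions of the Hodge filtration on each generalized eigenspace of the monodromy are ambient $C^1$ invariants of isolated hypersurface singularities.
\end{cor}

The weights of a weighted homogeneous germ can be normalized so that $0<w_i\le1/2$ \cite{KS}. Its spectrum, and that of any semi-weighted homogeneous germ with these weights, is given by
\begin{equation}\label{eq:wh}
\sum_jt^{\alpha_j}=\prod_{i=1}^n t^{w_i}\,\frac{1-t^{1-w_i}}{1-t^{w_i}} .
\end{equation}
The factors with $w_i<1/2$ cannot cancel one another, so the spectrum and $n$ determine the weights.

\begin{cor}
Two semi-weighted homogeneous germs whose zero sets are ambiently $C^1$ diffeomorphic have the same normalized weights.
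\end{cor}

\section{Final remarks and open questions}\label{sec:final}

Theorem \ref{thm:main} fails for homeomorphisms. The germs constructed in \cite{OA} are weighted homogeneous, topologically right equivalent, and of multiplicities $2$ and $3$. Exactly one of them has a normalized weight equal to $1/2$, so their spectra differ by \eqref{eq:wh}.

Theorem \ref{thm:lip} applies to maps which need not be $C^1$, but its proof requires the spectral numbers to move by less than $1$. We do not know whether the bound on the derivative can be removed.

\begin{question}
Do bi-Lipschitz right equivalent germs always have the same spectrum, or at least the same minimal exponent?
\end{question}

Gau and Lipman \cite{GL} assume only that the homeomorphism and its inverse are differentiable at the origin. Our argument needs control of the derivative at nearby points as well.

\begin{question}
Does Theorem \ref{thm:main} hold under the hypothesis of Gau and Lipman?
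\end{question}

Finally, the eigenvalues of $Q_\infty$ do not record the weight filtration, and the argument uses throughout that the critical point is isolated.

\begin{question}
Are the spectral pairs $C^1$ invariants? Is the spectrum of a non-isolated hypersurface singularity a $C^1$ invariant?
\end{question}

\end{document}
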